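\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\mr}[1]{\mathrm{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\z}{{\bf Z}}
\newcommand{\q}{{\bf Q}}
\newcommand{\qp}{{\bf Q}_p}
\newcommand{\zp}{{\bf Z}_p}
\newcommand{\fp}{{\bf F}_p}
\newcommand{\ra}{\rightarrow}
\newcommand{\ab}{\mr{ab}}
\newcommand{\Fr}{\mr{Fr}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cor}{cor}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\inv}{inv}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}
\title{Bernoulli numbers and the even part of Ihara's Galois Lie algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

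Let $p$ be an odd prime, $F = \q(\zeta_p)$ and $K = \q(\zeta_{p^\infty})$,
and let $\Omega$ be the maximal pro-$p$ extension of $F$ unramified outside
$p$. The outer Galois action on the pro-$p$ fundamental group $\pi_1$ of
${\bf P}^1 \setminus \{0,1,\infty\}$ cuts out a subfield $\Omega^*$ of
$\Omega$, and the nilpotent quotients of $\pi_1$ give a tower of fields
$\Omega^*_m$ between $K$ and $\Omega^*$. We determine, for every $p$ and every
$m$, the even part of the maximal abelian extension of $K$ in $\Omega^*_m$.
This locates, degree by degree, generators of the associated Lie algebra that
the Soul\'e elements do not supply.

Our notation is that of Sharifi \cite{sh-rel}. The field $\Omega^*_{m-1}$ is
the fixed field of the kernel of $G_K \ra \mr{Out}(\pi_1/\pi_1(m+1))$, where
$\pi_1(\cdot)$ is the lower central series. Put $G = \Gal(\Omega^*/K)$,
$F^mG = \Gal(\Omega^*/\Omega^*_{m-1})$ and $G_m = G/F^{m+1}G$. The groups
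$\gr^m \mf{g} = F^mG/F^{m+1}G$ form a graded $\zp$-Lie algebra $\mf{g}$, and
$\gr^m \mf{g}$ is a finite direct sum of copies of $\zp(m)$ \cite{ihara}. For
odd $m \ge 3$, choose $\sigma_m \in F^mG$ whose image under the Soul\'e
character $\kappa_m$ generates $\kappa_m(F^mG)$. Let $S$ and $\mf{s}$ be the
free pro-$p$ group and the free graded $\zp$-Lie algebra on symbols $s_m$ of
odd degree $m \ge 3$. Sending $s_m$ to $\sigma_m$ defines
\[ \Psi \colon S \ra G, \qquad \Psi_m \colon S \ra G_m, \qquad
   \psi \colon \mf{s} \ra \mf{g}. \]

By the theorems of Hain and Matsumoto \cite{hm} and Brown \cite{brown},
$\psi \otimes \qp$ is an isomorphism. Given this, the main results of
\cite{sh-rel} say that $\psi$ and $\Psi$ are isomorphisms if $p$ is regular,
and are not surjective if $p$ is irregular and Greenberg's pseudo-nullity
conjecture holds for $F$. The second proof is by contradiction, and gives
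neither the degree nor the size of the failure. In \cite[\S4]{sh-rel}, Sharifi
asks whether $\Psi_m$ first fails to be surjective at the first $m$ for which
$p$ divides the Bernoulli number $B_m$. McCallum and Sharifi \cite[\S9]{mcs}
related this question, under Vandiver's conjecture, to values of a cup product
pairing. Sharifi \cite{sh-eis} proved that pairing to be surjective for
$p < 1000$, which confirmed a conjecture of Ihara for $p = 691$ and $m = 12$.

Let $M$ be the maximal abelian extension of $K$ in $\Omega$, and set
$X = \Gal(M/K)$. Let $\gamma \in \Gal(K/F)$ have cyclotomic character
$\chi(\gamma) = 1+p$, and let $X^{(j)}$ be the eigenspace of $X$ for the $j$th
power of the Teichm\"uller character $\omega$. The largest quotient of $X$ with
Tate twist $j$ is
\[ X_j = X^{(j)}/(\gamma-(1+p)^j)X^{(j)}. \]
For even $j \ge 2$, this is $\Hom(K_{2j-2}(\z),\qp/\zp(j))$. Its order $n_j$ is
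the largest power of $p$ dividing the numerator of $B_j/j$. Let $M^+$ be the
subfield of $M$ whose Galois group over $K$ is the even part $X^+$ of $X$. Let
$P_m$ be the endomorphism of $X^+$ that acts on $X^{(i)}$ as
\[ \prod_{\substack{2 \le j \le m \\ j \equiv i \bmod p-1}} (\gamma-(1+p)^j). \]
Consideration of Tate twists shows that $\Omega^*_m \cap M^+$ is fixed by
$P_mX^+$. Our main theorem says that this is the only restriction.

\begin{theorem} \label{field}
  For every odd prime $p$ and every $m \ge 0$, the field
  $\Omega^*_m \cap M^+$ is the fixed field of $P_mX^+$. In particular,
  \[ [\Omega^*_m \cap M^+ : K] =
     \prod_{\substack{2 \le j \le m \\ j \text{ even}}} n_j. \]
\end{theorem}

Since $\mf{s}$ has no generators of even degree, the cokernel of $\gr^m\psi$
maps onto the $m$th graded piece of $\mf{g}^{\ab} = \mf{g}/[\mf{g},\mf{g}]$
when $m$ is even.

\begin{theorem} \label{abel}
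  For every odd prime $p$ and every even $m \ge 2$, there is a surjection
  \[ \gr^m \mf{g}^{\ab} \ra \Hom(K_{2m-2}(\z),\qp/\zp(m)), \]
  and it is an isomorphism if $m \le p+1$. In particular, the index of
  $\psi(\gr^m\mf{s})$ in $\gr^m\mf{g}$ is divisible by $n_m$.
\end{theorem}

Neither theorem assumes the conjecture of Greenberg or that of Vandiver, or
any bound on $p$. They yield the following form of the main theorem of
\cite{sh-rel}.

\begin{theorem} \label{main}
  Let $p$ be an irregular prime, and let $k$ be the least positive even
  integer such that $p$ divides $B_k$.
  \begin{enumerate}
    \item[a.] The map $\gr^m\psi$ is not surjective for $m = k$, for
    $m = k+3$, or for any $m \ge k+5$. The map $\Psi_m$ is not surjective for
    any $m \ge k$.
    \item[b.] The ratio of the rank of $\gr^m\psi \otimes \fp$ to the
    dimension of $\gr^m\mf{g} \otimes \fp$ tends to zero exponentially as
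    $m \ra \infty$.
    \item[c.] Suppose that Vandiver's conjecture holds for $p$. Then
    $\gr^m\psi$ is bijective in every degree not listed in (a), except for
    those $m \in \{k+2,k+4\}$ with $n_m > 1$. The cokernel of $\gr^k\psi$ is
    isomorphic to $X_k$, and $\Psi_m$ is surjective exactly when $m < k$.
  \end{enumerate}
\end{theorem}

Part (c) answers Sharifi's question under the hypothesis with which it is
discussed in \cite{sh-rel}.

The new generators also survive in Ihara's stable derivation algebra $\mc{D}$,
a graded Lie algebra over $\z$ defined without reference to Galois groups.
There is an embedding $\iota \colon \mf{g} \ra \mc{D} \otimes \zp$, and Ihara
observed a congruence modulo $691$ between brackets in $\gr^{12}\mc{D}$
\cite{ihara}. The next theorem extends this phenomenon to all even degrees.

\begin{theorem} \label{stable}
  Let $m \ge 2$ be even, and suppose that $\gr^j\mc{D}$ and $\gr^j\mf{s}$ have
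  the same rank for all $j \le m$. Then $\iota$ induces an injection
  $\gr^m\mf{g}^{\ab} \ra \gr^m\mc{D}^{\ab} \otimes \zp$ for every prime
  $p > m$. Hence the order of the finite group $\gr^m\mc{D}^{\ab}$ is
  divisible by the part of the numerator of $B_m/m$ that is prime to $m!$.
\end{theorem}

The equality of ranks is the Deligne--Drinfeld conjecture, which is proven in
the recent preprints \cite{openai,willwacher,hirose}. Independently of them,
Theorem \ref{stable} shows that if $p$ is irregular, then $\mc{D} \otimes \zp$
is not generated by one element in each odd degree $\ge 3$. Indeed, such
generation would force the equality of ranks.

The arithmetic input to all of these results is a form of the surjectivity
conjectured in \cite{mcs}, in which the twists of the two factors are
restricted. For odd $i \ge 3$, let $\eta_i \in H^1(\z[1/p],\fp(i))$ be
Soul\'e's cyclotomic class, recalled in Section \ref{relations}.

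\begin{theorem} \label{cup}
  Let $k$ be even with $4 \le k \le p-3$. Then $H^2(\z[1/p],\fp(k))$ is
  spanned by the classes $\eta_i \cup \eta_{k-i}$ with $i$ odd and
  $3 \le i \le k-3$.
\end{theorem}

The restriction on $i$ is what places the new generators in the correct
degree. Our proof uses no modular curves, but its first step comes from the
circle of ideas around Sharifi's conjectures \cite{sh-rec,fk}. Busuioc
\cite{busuioc} and Sharifi \cite{sh-rec} saw that symbols of cyclotomic units
satisfy Manin's relations. Sharifi and Venkatesh \cite{sv}, and then Xu (see
\cite{sh-lens}), explained the Hecke relations by a cocycle for $\mr{GL}_2$
with values in $K_2$ of a torus. In Section \ref{relations} we use a version of
that cocycle, written in terms of Shintani cones, and keep track of its terms
at the origin. Corollary \ref{two}a is an analogue at a prime $\ell \ne p$ of
the link between $U_p-1$ and cup products with $p$ found in \cite{sh-eis}. In
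Section \ref{generation} we choose $\ell$ by the Chebotarev density theorem. The
possible failure of Vandiver's conjecture is handled there by taking a leading
coefficient in a group ring, in the manner of Mazur--Tate and Kolyvagin.
Theorems \ref{field}--\ref{main} are proven in Section \ref{proofs}. The last
section proves Theorem \ref{stable} and records what we have not proven.

\section{Relations among cup products} \label{relations}

For a multiple $N$ of $p$, let $\mc{G}_N$ be the Galois group of the maximal
extension of $\q$ unramified outside $N$ and $\infty$. With $p$-primary
coefficients, its cohomology is the \'etale cohomology of $\z[1/N]$ and
vanishes above degree $2$. We identify units with their Kummer classes and put
$\zeta_n = e^{2\pi i/n}$. For a root of unity $z \ne 1$, set
$u(z) = (1-z)(1-z^{-1})$. For odd $i \ge 3$, define
\[ \eta_i = \Cor_{F/\q}\bigl(\zeta_p^{\otimes(i-1)} \cup u(\zeta_p)\bigr)
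   \in H^1(\mc{G}_p,\fp(i)). \]

In this section and the next, $k$ is as in Theorem \ref{cup}. We write
$\eta = \eta_{k-1}$, and $C$ denotes the span of the cup products in that
theorem. For a prime $\ell \ne p$, let $C_\ell$ be the image of $C$ in
$H^2(\mc{G}_{p\ell},\fp(k))$.

Suppose that $n$ and $\alpha \in \q$ are units in $\z[1/N]$. Define a unit
$u_\alpha$ on the finite \'etale $\z[1/N]$-scheme $\mu_n$ by
$u_\alpha(z) = u(z)$ for $z \ne 1$ and $u_\alpha(1) = \alpha^2$. If $d$ is a
positive integer that is a unit in $\z[1/N]$, the identity
$\prod_{y^d = z}(1-Ty) = 1-T^dz$ gives
\begin{equation} \label{norm}
  \text{the norm of } u_{\alpha/d} \text{ under }
  \mu_{nd} \xrightarrow{\ d\ } \mu_n \text{ is } u_\alpha.
\end{equation}

Fix $\xi = (1,-1) \in \q^2$ and a power $q = p^r$. A \emph{frame} is a
positively oriented basis $(v,w)$ of $\q^2$ lying in the closed first quadrant.
If $\xi = \alpha v+\beta w$, then $\alpha$, $\beta$ and $\alpha-\beta$ are
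nonzero. Put $L_{v,w} = \z v+\z w$. We say that the frame is \emph{adapted} to
a function $\varphi \colon \q^2 \ra \z/q$ if $\varphi$ is invariant under
translation by $L_{v,w}$ and, for some multiple $n$ of $q$, it is supported on
$n^{-1}L_{v,w}$ and satisfies $\varphi(cx) = c^{k-2}\varphi(x)$ there for all
integers $c$ prime to $n$. In that case, identify $n^{-1}L_{v,w}/L_{v,w}$ with
the geometric points of $Y = \mu_n \times \mu_n$ by
\[ (av+bw)/n \mapsto (z_1,z_2) = (\zeta_n^a,\zeta_n^b). \]
The homogeneity of $\varphi$ says that $\varphi \cdot \zeta_q^{\otimes(k-2)}$
is a global section of $\z/q(k-2)$ on $Y$, which we again call $\varphi$. When
$n$, $\alpha$ and $\beta$ are units in $\z[1/N]$, we set
\[ [v,w]_\varphi = \Tr_{Y/\z[1/N]}\bigl(\varphi \cup u_\alpha(z_1) \cup
   u_\beta(z_2)\bigr) \in H^2(\mc{G}_N,\z/q(k)). \]
This is independent of $n$, additive in $\varphi$, and compatible with
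reduction modulo $p$.

\begin{lemma} \label{cones}
  Let $(v,w)$ be adapted to $\varphi$. Whenever $N$ is such that all terms are
  defined, we have:
  \begin{enumerate}
    \item[a.] $[dv,w]_\varphi = [v,w]_\varphi = [v,dw]_\varphi$ for positive
    integers $d$;
    \item[b.] $[v,w]_\varphi = [v,v+w]_\varphi+[v+w,w]_\varphi$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  For the frame $(dv,w)$, the function $\varphi$ is supported on
  $\mu_{nd} \times \mu_n$ and is pulled back from $Y$ by
  $(z_1,z_2) \mapsto (z_1^d,z_2)$, while $\alpha$ is replaced by $\alpha/d$.
  So (a) follows from \eqref{norm} and the projection formula.

  The frames on the right of (b) generate $L_{v,w}$, and their coordinates on
  $Y$ are $(z_1/z_2,z_2)$ and $(z_1,z_2/z_1)$. Put
  \[ A = u_\alpha(z_1), \qquad B = u_\beta(z_2), \qquad
     D = u_{\alpha-\beta}(z_1/z_2) = u_{\beta-\alpha}(z_2/z_1). \]
  It suffices to show that $A \cup B = D \cup B+A \cup D$. As $q$ is odd, the
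  cup product is alternating, and this equation is equivalent to
  $(A/D) \cup (B/D) = 0$. We check it on each component of $Y$, using the
  Steinberg relation $t \cup (1-t) = 0$ for units $t$ and $1-t$.

  If exactly one of $z_1$, $z_2$, $z_1/z_2$ is $1$, then two of $A$, $B$, $D$
  are equal, and the claim is clear. If $z_1 = z_2 = 1$, then $A/D = t^2$ and
  $B/D = (1-t)^2$ with $t = \alpha/(\alpha-\beta)$. In the remaining case, put
  $t = (1-z_1)/(z_2-z_1)$. Replacing $z_1$ and $z_2$ by their inverses carries
  $t$ to $z_2t$ and $1-t$ to $z_1(1-t)$. Hence
  \[ A/D = z_2t^2, \qquad B/D = z_1(1-t)^2, \qquad z_2t+z_1(1-t) = 1. \]
  We have $z_2 \cup z_1 = 0$, since $z_1$ and $z_2$ are powers of one root of
  unity. The Steinberg relations for $t$ and $z_2t$ therefore give
  $z_2 \cup (1-t)+t \cup z_1 = 0$, and expanding $(A/D) \cup (B/D)$ gives zero.
\end{proof}

Fix a prime $\ell \ne p$. Let $L \subset \q^2$ be a lattice with
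$L[1/p\ell] = \z[1/p\ell]^2$, and let $f$ be a homogeneous polynomial of degree
$k-2$ with integer coefficients in a basis of $L$. We write $f1_L$ for the
function equal to $f$ on $L$ and to zero elsewhere. If $\varphi$ is the
reduction modulo $p$ of a linear combination of such functions, put
\[ \Phi(\varphi) = [(n,0),(0,n)]_\varphi \in H^2(\mc{G}_{p\ell},\fp(k)). \]
Here $n$ is any product of powers of $p$ and $\ell$ for which the frame is
adapted, and by Lemma \ref{cones}a the choice does not matter.

\begin{prop} \label{lower}
  Let $v_L = (s,0)$ and $w_L = (0,t)$ be the primitive vectors of $L$ on the
  positive axes, and let $d$ be the covolume of $L$. Then
  \[ \Phi(f1_L) \equiv f(w_L) \cdot (t/d)^2 \cup \eta
     - f(v_L) \cdot (s/d)^2 \cup \eta \pmod{C_\ell}. \]
\end{prop}

\begin{proof}
  We work modulo $q = p^r$, with $r$ to be chosen, and take
  $\varphi = f1_L$. Choose vectors $v_L = v_0,v_1,\ldots,v_h = w_L$ such that
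  each $(v_j,v_{j+1})$ is both a frame and a basis of $L$. For instance, take
  the points of $L$ on the compact edges of the convex hull of its nonzero
  points in the quadrant. Any frame contained in $qL$ is adapted to $\varphi$.
  If a ray lies strictly between the rays of such a frame $(v,w)$, then after
  multiplying $v$ and $w$ by positive integers it passes through $v+w$. Lemma
  \ref{cones} therefore gives
  \begin{equation} \label{path}
    [qv_0,qv_h]_\varphi = \sum_{j=0}^{h-1} [qv_j,qv_{j+1}]_\varphi
  \end{equation}
  in $H^2(\mc{G}_N,\z/q(k))$ for some multiple $N$ of $p\ell$. All frames used
  may be taken to be $q$ times frames that are independent of $r$, so $N$ may
  be taken independent of $r$. The left side is inflated from
  $\mc{G}_{p\ell}$, where it reduces modulo $p$ to $\Phi(f1_L)$.

  For $i \ge 2$, let $\theta_i \in H^1(\mc{G}_p,\z/q(i))$ be the trace of
  $z^{\otimes(i-1)} \cup u(z)$ from $\mu_q-\{1\}$. The automorphism
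  $z \mapsto z^{-1}$ shows that $\theta_i = 0$ for even $i$. For odd $i$, only
  the primitive roots of unity contribute modulo $p$, so $\theta_i$ reduces to
  $\eta_i$ by the norm compatibility of the $u(\zeta_{p^r})$.

  Let $(v,w)$ be a frame that is a basis of $L$. Write
  $\xi = \alpha v+\beta w$ and
  \[ f(av+bw) = \sum_{i=1}^{k-1} c_ia^{i-1}b^{k-i-1}, \]
  so that $c_1 = f(w)$ and $c_{k-1} = f(v)$. We compute $[qv,qw]_\varphi$ on
  $\mu_q \times \mu_q$, where the trace of each monomial is a cup product of
  two traces. By \eqref{norm}, the trace of $u_{\alpha/q}$ is the class of
  $\alpha^2$, and similarly for $\beta$. Thus
  \[ [qv,qw]_\varphi = f(w) \cdot \alpha^2 \cup \theta_{k-1}
     - f(v) \cdot \beta^2 \cup \theta_{k-1}
     + \sum_{\substack{3 \le i \le k-3 \\ i \text{ odd}}}
       c_i\,\theta_i \cup \theta_{k-i}. \]
  Put $\delta(x) = (\det(\xi,x)/d)^2$. Then $\alpha^2 = \delta(w)$ and
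  $\beta^2 = \delta(v)$, so the terms involving $\theta_{k-1}$ telescope in
  \eqref{path}. We conclude that, for suitable integers $c_i'$, the class
  \[ [qv_L,qw_L]_\varphi - f(w_L) \cdot \delta(w_L) \cup \theta_{k-1}
     + f(v_L) \cdot \delta(v_L) \cup \theta_{k-1}
     - \sum_{\substack{3 \le i \le k-3 \\ i \text{ odd}}}
       c_i'\,\theta_i \cup \theta_{k-i} \]
  of $H^2(\mc{G}_{p\ell},\z/q(k))$ vanishes upon inflation to $\mc{G}_N$. Note
  that $\delta(w_L) = (t/d)^2$ and $\delta(v_L) = (s/d)^2$ are units in
  $\z[1/p\ell]$.

  By the localization sequence, this class lies in the image of the sum of the
  groups $H^0({\bf F}_{\ell'},\z/q(k-1))$ over the primes $\ell'$ dividing $N$
  but not $p\ell$. Choose $r$ so that $q$ divides none of the integers
  $(\ell')^{k-1}-1$. Then reduction modulo $p$ maps each of these groups to
  zero in $H^0({\bf F}_{\ell'},\fp(k-1))$. The localization sequence is natural
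  in the coefficients, so our class reduces to zero in
  $H^2(\mc{G}_{p\ell},\fp(k))$.
\end{proof}

\begin{cor} \label{two}
  Let $\ell \ne p$ be a prime.
  \begin{enumerate}
    \item[a.] We have $(\ell^{k-1}-1) \cdot \ell \cup \eta \in C_\ell$.
    \item[b.] Suppose that $\eta = 0$. If $n = \ell p^s$ with $s \ge 1$ and
    $a$ is prime to $n$, then
    \[ \Cor_{\q(\zeta_n)/\q}\bigl(\zeta_p^{\otimes(k-2)} \cup u(\zeta_n^a)
       \cup u(\zeta_n)\bigr) \in C_\ell. \]
  \end{enumerate}
\end{cor}

\begin{proof}
  Take $f(x,y) = y^{k-2}$, so that $f(v_L) = 0$ for every $L$. Summing over
  the $\ell+1$ sublattices $L$ of index $\ell$ in $\z^2$, we have
  \[ \sum_L f1_L = f1_{\z^2}+\ell \cdot f1_{\ell\z^2}. \]
  We apply Proposition \ref{lower} to each term. The ratio $t/d$ is $1$ except
  for the lattices $\ell\z \oplus \z$ and $\ell\z^2$. For these it is
  $\ell^{-1}$, and $f(w_L)$ is $1$ and $\ell^{k-2}$ respectively. Hence
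  $(1-\ell^{k-1}) \cdot \ell^{-2} \cup \eta \in C_\ell$, which proves (a).

  For (b), let $L$ consist of the $(x,y) \in \z^2$ with $x \equiv ay \bmod n$,
  and let $L'$ be the sublattice on which $\ell$ divides $y$. Modulo $p$, the
  function $\varphi = f1_L-f1_{L'}$ has the value $c^{k-2}$ on $c(a,1)+n\z^2$
  for $c$ prime to $n$, and it vanishes elsewhere. The class in (b) is
  therefore $\Phi(\varphi)$, which lies in $C_\ell$ by Proposition \ref{lower}.
\end{proof}

\section{Generation by cup products} \label{generation}

Fix a decomposition group $D_p$ at $p$ in $\mc{G}_p$, and let $H$ be the
subgroup of $\mc{G}_p$ that fixes $F$. For $j \not\equiv 0 \bmod p-1$, let
$W(j)$ be the group of classes in $H^1(\mc{G}_p,\fp(j))$ that are locally
trivial at $p$. We always represent them by cocycles vanishing on $D_p$. Since
the prime of $F$ above $p$ is principal, $W(j)$ is dual to the
$\omega^j$-eigenspace of the class group of $F$ modulo $p$. As
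$H^2(\qp,\fp(1-j)) = 0$, Poitou--Tate duality \cite[I.4]{milne} gives a perfect
pairing
\[ \langle\ ,\ \rangle \colon H^2(\mc{G}_p,\fp(1-j)) \times W(j) \ra \fp. \]
Up to sign, $\langle c,z \rangle$ is the local invariant $\inv_p(\epsilon)$ of
any $2$-cochain $\epsilon$ of $\mc{G}_p$ with $d\epsilon = c \cup z$.

Let $z \in W(j)$, and let $a$ be a $1$-cocycle of $\mc{G}_p$ with values in
$\fp(i)$, where $e = 1-i-j$ is $0$ or $1$. The groups $H^2(\mc{G}_p,\fp)$ and
$H^2(\mc{G}_p,\mu_p)$ vanish, so there is a $1$-cochain $h$ with
$dh = a \cup z$. Its restriction to $D_p$ is a cocycle. If $e = 1$, we subtract
a character of the cyclotomic $\zp$-extension to make this restriction
unramified. If $e = 0$, we subtract a multiple of the Kummer cocycle of $p$ to
make it the class of a unit. We then call $h$ a \emph{normalized primitive} of
$a \cup z$. For $\sigma,\tau \in H$ and $g \in \mc{G}_p$, the equation
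$dh = a \cup z$ gives
\begin{equation} \label{comm}
  h([\sigma,\tau]g) = h(g)+a(\tau)z(\sigma)-a(\sigma)z(\tau).
\end{equation}
The values of $a$, $z$ and $\chi$ at $[\sigma,\tau]g$ are the same as at $g$.

\begin{lemma} \label{pairing}
  Let $\Fr \in \mc{G}_p$ be a Frobenius element at a prime $\ell \ne p$, with
  $a(\Fr) = z(\Fr) = 0$. If $e = 1$, let $b$ be the Kummer class of $\ell$. If
  $e = 0$, suppose that $\ell \equiv 1 \bmod p$, and let $b$ be a character of
  order $p$ and conductor $\ell$. Suppose that $c \in H^2(\mc{G}_p,\fp(1-j))$
  inflates to $b \cup a$ on $\mc{G}_{p\ell}$. Then $\langle c,z \rangle = 0$ if
  and only if $h(\Fr) = 0$.
\end{lemma}

\begin{proof}
  Choosing cocycles, write $c = b \cup a+dy$ on $\mc{G}_{p\ell}$, and take
  $\epsilon$ as above. Then $\epsilon+b \cup h-y \cup z$ is a $2$-cocycle of
  $\mc{G}_{p\ell}$ with values in $\mu_p$, so its invariants at $p$ and $\ell$
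  sum to zero. The cochain $y \cup z$ vanishes on both decomposition groups. At
  $p$, the class $b \cup h$ is the cup product of a unit and an unramified
  character, so it is trivial. At $\ell$, the cocycle $\epsilon$ is unramified,
  so it is trivial. Hence $\langle c,z \rangle = \pm\inv_\ell(b \cup h)$. At
  $\ell$, the class $b$ is ramified and $h$ is an unramified homomorphism, and
  local duality gives the result.
\end{proof}

Corollary \ref{two}a says nothing if $\eta = 0$, and the next proposition
provides a substitute. Let $\q_t$ be the subfield of degree $p^t$ in
$\q(\zeta_{p^{t+1}})$. Let $y_t$ be the corestriction of
$\zeta_p^{\otimes(k-2)} \cup u(\zeta_{p^{t+1}})$ to $\q_t$. The $y_t$ are
compatible under corestriction, and $y_t$ vanishes only if the
$\omega^{2-k}$-component of $u(\zeta_{p^{t+1}})$ is a $p$th power. By Iwasawa's
theorem \cite[\S13.8]{wash}, the $\omega^{2-k}$-eigenspace of the inverse limit
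of the local units is free of rank one over the Iwasawa algebra, and the
cyclotomic units in it are generated by the multiple of a basis given by the
$p$-adic $L$-function. That power series is not divisible by $p$ \cite{fw}. We
may therefore fix $t \ge 1$ with $y_{t-1} \ne 0$.

\begin{prop} \label{leading}
  Suppose that $\eta = 0$. Let $\ell$ be a prime such that
  $\ell \equiv 1+p^t \bmod p^{t+1}$ and $p$ is not a $p$th power modulo $\ell$.
  Let $b$ be a character of order $p$ and conductor $\ell$. Then there is a
  nonzero $x \in H^1(\mc{G}_{p\ell},\fp(k-1))$ such that
  \[ b \cup x = 0 \qquad \text{and} \qquad \ell \cup x \in C_\ell. \]
\end{prop}

\begin{proof}
  Let $E'$ be the subfield of degree $p^t$ in $\q(\zeta_\ell)$, and put
  $E = \q_tE'$, $\Delta = \Gal(E/\q)$ and $n = \ell p^{t+1}$. Choose generators
  $1+T$ of $\Gal(E/E')$ and $1+U$ of $\Gal(E/\q_t)$, so that
  \[ R = \fp[\Delta] = \fp[T,U]/(T^{p^t},U^{p^t}). \]
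  Let $R^+$ and $R^-$ denote $R$ with $\mc{G}_{p\ell}$ acting through its map
  to $\Delta$ and through the inverse of that map. By Shapiro's lemma, the
  corestrictions to $E$ of $u(\zeta_n)$ and
  $\zeta_p^{\otimes(k-2)} \cup u(\zeta_n)$ give classes
  \[ u \in H^1(\mc{G}_{p\ell},R^-(1)), \qquad
     y \in H^1(\mc{G}_{p\ell},R^+(k-1)). \]
  Multiplication in $R$ gives
  $u \cup y \in H^2(\mc{G}_{p\ell},\fp(k)) \otimes R$. Its coefficients in the
  basis $\Delta$ are the classes $\Cor_{E/\q}(\sigma u \cup y)$ with
  $\sigma \in \Delta$. By the projection formula, each is a sum of classes as
  in Corollary \ref{two}b. Thus
  \begin{equation} \label{theta}
    u \cup y \in C_\ell \otimes R.
  \end{equation}

  Order the monomials in $T$ and $U$ by total degree, and within each degree by
  decreasing power of $U$. Thus $1 < U < T < U^2 < \cdots$, and the order is
  compatible with multiplication. Let $I_\mu$ be the ideal spanned by the
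  monomials $\ge \mu$. No subquotient of $R^-(1)$ or $R^+(k-1)$ has nonzero
  invariants, so $H^1$ is left exact on these subquotients. A nonzero class
  therefore has a \emph{leading monomial}, the largest $\mu$ such that the
  class comes from $I_\mu$. It also has a nonzero \emph{leading coefficient},
  its image under the map $I_\mu \ra \fp$ that takes the coefficient of $\mu$.

  By the norm relations for cyclotomic units, the image of $u$ modulo $T$ is
  $(1-\Fr_p^{\pm1})u'$, where $u'$ is the class of the norm to $E'$ of
  $u(\zeta_\ell)$. The augmentation of $u'$ is the class of $\ell^2$. Our
  hypothesis says that $\Fr_p$ generates $\Gal(E'/\q)$, so $1-\Fr_p^{\pm1}$ is
  a unit times $U$ in $R/(T)$. Hence $u$ has leading monomial $U$, and its
  leading coefficient is a nonzero multiple of the class of $\ell$.

  Similarly, the image of $y$ modulo $U$ is $(1-\Fr_\ell^{\pm1})y_t$, which is
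  a unit times $T^{\nu}y_t$ for $\nu = p^{t-1}$. The image of $y_t$ modulo
  $T^\nu$ is $y_{t-1} \ne 0$, and multiplication by $T^\nu$ embeds
  $R/(U,T^\nu)$ in $R/(U,T^{2\nu})$. So $y$ is nonzero modulo $(U,T^{2\nu})$,
  and its leading monomial $\mu$ has degree less than $2\nu$. In particular,
  $\mu U \ne 0$ in $R$. Let $x$ be the leading coefficient of $y$. The
  coefficient of $\mu U$ in $u \cup y$ is a nonzero multiple of $\ell \cup x$,
  so $\ell \cup x \in C_\ell$ by \eqref{theta}.

  Finally, the monomials $> \mu$ other than $\mu U$ span an ideal. Indeed, if
  $\mu'T = \mu U$, then $\mu' < \mu$. The quotient of $I_\mu$ by this ideal has
  basis $\mu$, $\mu U$ and is killed by $T$. It is therefore an extension of
  $\fp$ by $\fp$ whose class is a nonzero multiple of $b$. The class $x$ lifts
  to the twist of this extension by $k-1$, so $b \cup x = 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cup}]
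  Suppose that the theorem is false, and choose a nonzero $z \in W(1-k)$
  orthogonal to $C$. We have $1-k \not\equiv k-1 \bmod p-1$. Otherwise
  $k-1 = (p-1)/2$ is odd, and $z \ne 0$ implies that $p$ divides the class
  number of $\q(\sqrt{-p})$, which is less than $p$. It follows that
  \begin{equation} \label{twists}
    0, \quad 1, \quad k-1, \quad 2-k, \quad 1-k
  \end{equation}
  are distinct modulo $p-1$. Bases of the groups $H^1(\mc{G}_p,\fp(j))$ for
  these $j$ thus restrict to linearly independent characters of $H$.

  Suppose first that $\eta \ne 0$. Choose $g_0 \in D_p$ with
  $\chi(g_0) = -1$. Then $z(g_0) = 0$, and since $g_0$ acts by $-1$ on
  $\fp(k-1)$, we may represent $\eta$ by a cocycle with $\eta(g_0) = 0$. Let $h$
  be a normalized primitive of $\eta \cup z$. As $\eta$ and $z$ are independent
  on $H$, equation \eqref{comm} gives $g = [\sigma,\tau]g_0$ with $h(g) \ne 0$.
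  By the Chebotarev density theorem, there is a prime $\ell \equiv -1 \bmod p$
  with a Frobenius element at which $\eta$, $z$ and $h$ have the same values as
  at $g$. By Corollary \ref{two}a, some $c \in C$ inflates to
  $\ell \cup \eta$. Lemma \ref{pairing} gives $\langle c,z \rangle \ne 0$, a
  contradiction.

  Now suppose that $\eta = 0$. Then the $\omega^{2-k}$-component of
  $u(\zeta_p)$ is a $p$th power. In each nontrivial even eigenspace, the
  $p$-part of the index of the cyclotomic units equals the order of the
  $p$-part of the class group (\cite{mw}; see \cite[Ch.\ 15]{wash}). Hence
  $W(2-k)$ has dimension $s \ge 1$. By duality and the Euler characteristic
  formula, $H^1(\mc{G}_p,\fp(k-1))$ has dimension $s+1$. Choose bases
  $w_1,\ldots,w_s$ and $x_0,\ldots,x_s$ of these two groups. Choose normalized
  primitives $h$ of $x_0 \cup z$ and $h_{ij}$ of $x_i \cup w_j$. There is an
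  element $g \in H$ such that:
  \begin{enumerate}
    \item[(i)] $\chi(g) \equiv 1+p^t \bmod p^{t+1}$;
    \item[(ii)] $x_1$, $w_1$ and the Kummer character of $p$ are nonzero at
    $g$, while $z$ and all other $x_i$ and $w_j$ vanish at $g$;
    \item[(iii)] $h(g) \ne 0$, and $h_{ij}(g) = \delta_{ij}$ for all $i$ and
    $j$.
  \end{enumerate}
  Indeed, (i) and (ii) are compatible because the twists \eqref{twists} are
  distinct. To arrange (iii), choose elements of $H$ dual to the independent
  characters $x_i$, $w_j$ and $z$. By \eqref{comm}, multiplying $g$ by a
  commutator of two of them alters any chosen one of the values in (iii),
  without affecting the others or (i) and (ii).

  Choose a prime $\ell$ with a Frobenius element $\Fr$ satisfying (i)--(iii),
  and let $b$ and $x$ be as in Proposition \ref{leading}. The invariant of
  $x \cup w_1$ at $p$ is zero, so its invariant at $\ell$ is zero as well. As
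  $w_1(\Fr) \ne 0$, the class $x$ is unramified at $\ell$, and we may write
  $x = \sum a_ix_i$. The vanishing of $b \cup x$ locally at $\ell$ gives
  $x(\Fr) = 0$, so $a_1 = 0$. For $j \ge 2$, we apply Lemma \ref{pairing} to
  the pair $(x,w_j)$, with $c = 0$ and the primitive $\sum_i a_ih_{ij}$. This
  gives $a_j = 0$. Hence $x$ is a nonzero multiple of $x_0$, and some $c \in C$
  inflates to $\ell \cup x_0$. Lemma \ref{pairing} and (iii) give
  $\langle c,z \rangle \ne 0$, again a contradiction.
\end{proof}

\section{Proofs of the main results} \label{proofs}

We recall some standard facts. For $j \ge 2$, the group
$H^2(\mc{G}_p,\zp(j))$ is finite \cite{soule} and is isomorphic to
$K_{2j-2}(\z) \otimes \zp$ \cite[Ch.\ VI]{weibel}. It has order $n_j$ for even
$j$ \cite{mw}, and it vanishes for odd $j$ if Vandiver's conjecture holds for
$p$. By inflation-restriction,
\[ H^1(\mc{G}_p,\qp/\zp(j)) = \Hom(X_j,\qp/\zp(j)). \]
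Consequently $X_j$ has $\zp$-rank $1$ for odd $j$ and rank $0$ for even $j$,
and its torsion subgroup is dual to $H^2(\mc{G}_p,\zp(j))$. The module $X^+$ is
finitely generated and torsion over the Iwasawa algebra and has no nonzero
finite submodule \cite[Ch.\ XI]{nsw}. So for even $j \ge 2$, the endomorphism
$\gamma-(1+p)^j$ of $X^{(j)}$, which has finite cokernel, is injective. It
follows that
\begin{equation} \label{layers}
  P_{j-1}X^+/P_jX^+ \cong X_j \qquad \text{for even } j \ge 2.
\end{equation}

The following lemma combines the argument of \cite{hm} with Brown's theorem.

\begin{lemma} \label{weights}
  Let $V$ be a continuous finite-dimensional $\qp$-representation of
  $\mc{G}_p$ with a filtration
  $V = V^0 \supseteq \cdots \supseteq V^{m+1} = 0$ such that $V^j/V^{j+1}$ is a
  direct sum of copies of $\qp(j)$. Suppose that no two consecutive graded
  pieces are both nonzero. Then the elements fixing $\Omega^*_m$ act trivially
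  on $V$.
\end{lemma}

\begin{proof}
  The action of $G_K$ is unipotent, so it factors through $\Gal(\Omega/K)$. Let
  $\Pi$ be the image of that group in $G_m \times \mr{GL}(V)$. It is a
  torsion-free nilpotent $p$-adic Lie group. As a Galois module under
  conjugation, its $\qp$-Lie algebra $\mf{p}$ has composition factors $\qp(j)$
  with $2 \le j \le m$. A lift of $\gamma$ acts semisimply on $V$ and on the
  Lie algebra of $G_m$, since it acts by distinct scalars on their graded
  pieces. Its eigenspaces therefore make $\mf{p}$ a graded Lie algebra. The
  degree $j$ part of $\mf{p}^{\ab}$ is a quotient of $X_j \otimes \qp$. Thus
  $\mf{p}$ is generated by at most one element in each odd degree $\ge 3$, and
  \[ \dim \mf{p} \le \sum_{j \le m} \mr{rank}\, \gr^j\mf{s} = \dim G_m. \]
  The equality holds because $\psi \otimes \qp$ is an isomorphism. The
  surjection $\Pi \ra G_m$ thus has finite kernel, and hence is an isomorphism.
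\end{proof}

\begin{proof}[Proof of Theorem \ref{field}]
  The group $\Gal((\Omega^*_m \cap M^+)/K)$ is filtered by quotients of the
  modules $\gr^j\mf{g}$ with $3 \le j \le m$, so it is killed by $P_m$. We
  prove the opposite inclusion one eigenspace at a time. Let $k$ be even with
  $2 \le k \le p-1$. We may suppose that $m \ge k$ and $X^{(k)} \ne 0$. Then
  $X_k \ne 0$ by Nakayama's lemma, so $4 \le k \le p-3$.

  Let $\Lambda = \zp[[\Gal(K/\q)]]$ with its tautological Galois action. Let
  $A$ be the quotient of its $\omega^k$-component by the polynomial defining
  $P_m$ on $X^{(k)}$. This is a local ring, free over $\zp$, whose residue
  field is the Galois module $\fp(k)$. The representation $A \otimes \qp$ is
  the sum of the $\qp(j)$ with $k \le j \le m$ and $j \equiv k \bmod p-1$. As
  $A$ is generated over $\zp$ by one element, $A \otimes \qp/\zp$ is isomorphic
  as an $A$-module to the Pontryagin dual of $A$. Since $\gamma-1$ is
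  surjective on it, inflation-restriction gives
  \[ H^1(\mc{G}_p,A \otimes \qp/\zp) = \Hom_\Lambda(X,A \otimes \qp/\zp)
     \cong \Hom(X^{(k)}/P_mX^{(k)},\qp/\zp). \]
  It therefore suffices to show that every cocycle $c$ with values in
  $A \otimes \qp/\zp$ vanishes on the elements fixing $\Omega^*_m$.

  The units $u(\zeta_{p^r})$ define a class in $H^1(\mc{G}_p,\Lambda(1))$. For
  odd $i$ with $3 \le i \le k-3$, both $\zp(i)$ and $A(-i)$ are quotients of
  $\Lambda(1)$. We obtain classes
  \[ \hat\eta_i \in H^1(\mc{G}_p,\zp(i)), \qquad
     b_i \in H^1(\mc{G}_p,A(-i)) \]
  lifting $\eta_i$ and $\eta_{k-i}$. The functor $H^2(\mc{G}_p,\cdot)$ is right
  exact. By Theorem \ref{cup} and Nakayama's lemma, the products
  $b_i \cup \hat\eta_i$ generate $H^2(\mc{G}_p,A)$ over $A$. In particular, the
  image of $c$ under the connecting map is an $A$-linear combination of them.
  After choosing cocycles, we may thus lift $c$ to a continuous cochain
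  $\tilde{c} \colon \mc{G}_p \ra A \otimes \qp$ with
  \begin{equation} \label{cochain}
    d\tilde{c} = -\sum_i a_ib_i \cup \hat\eta_i \qquad (a_i \in A).
  \end{equation}

  Equation \eqref{cochain} says that the formula
  \[ g(a,(t_i),s) = \Bigl(ga+\sum_i a_ib_i(g) \otimes gt_i+s\tilde{c}(g),\
     (gt_i+s\hat\eta_i(g)),\ s\Bigr) \]
  defines an action of $\mc{G}_p$ on
  \[ V = (A \otimes \qp) \oplus \bigoplus_i \qp(i) \oplus \qp. \]
  The twists in $V$ are $0$, odd integers between $3$ and $k-3$, and even
  integers between $k$ and $m$. No two are consecutive, so Lemma \ref{weights}
  applies. Hence $\tilde{c}$ vanishes on the elements fixing $\Omega^*_m$, and
  so does $c$. The formula for the degree follows from \eqref{layers}.
\end{proof}

\begin{lemma} \label{small}
  For $2 \le m \le p+1$, the group $\gr^m\mf{g}^{\ab}$ is a quotient of $X_m$.
\end{lemma}

\begin{proof}
  We may suppose that $m \ge 3$. The group $G_m$ is nilpotent of class at most
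  $m/3 < p$. Under the Lazard correspondence \cite{lazard}, it corresponds to a
  filtered $\zp$-Lie algebra $\mf{l}$ with the same abelianization, whose
  associated graded Lie algebra is the quotient of $\mf{g}$ by its part of
  degree $> m$. Let $\delta \in \Gal(\Omega/\q)$ be an element of order $p-1$
  lifting a generator of $\Gal(F/\q)$. It acts on $\gr^j\mf{g}$ by
  $\omega(\delta)^j$, and these eigenvalues are distinct modulo $p$ for
  $3 \le j \le p+1$. The eigenspaces of $\delta$ therefore split the filtration
  of $\mf{l}$ and identify $\mf{l}$ with its associated graded Lie algebra. So
  $\gr^m\mf{g}^{\ab}$ is the $\omega^m$-eigenspace of $G_m^{\ab}$. This
  eigenspace is a quotient of $X$. It is also the image of $\gr^m\mf{g}$, so
  it has Tate twist $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{abel}]
  By Theorem \ref{field} and \eqref{layers}, restriction maps $\gr^m\mf{g}$
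  onto
  \[ \Gal\bigl((\Omega^*_m \cap M^+)/(\Omega^*_{m-1} \cap M^+)\bigr)
     \cong X_m. \]
  It kills brackets, as $M^+/K$ is abelian. If $m \le p+1$, then the order of
  $\gr^m\mf{g}^{\ab}$ is at most that of $X_m$ by Lemma \ref{small}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
  The group $S$ has a filtration with associated graded Lie algebra $\mf{s}$,
  and $\Psi$ induces $\psi$ \cite{ihara,sh-rel}. Since $\psi$ is injective,
  this filtration is the inverse image of that of $G$. Hence $\Psi_m$ is
  surjective if and only if $\gr^j\psi$ is surjective for all $j \le m$. It
  remains to prove the assertions about $\psi$.

  Let $\mf{a}$ be the kernel of $\psi \otimes \fp$. The source and target of
  $\gr^m\psi$ are free of the same rank, so $\gr^m\psi$ is surjective if and
  only if $\gr^m\mf{a} = 0$. By Theorem \ref{abel}, the ideal $\mf{a}$ contains
  a nonzero element $\rho$ of degree $k$. In a free Lie algebra over a field,
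  commuting elements are linearly dependent. So $[\rho,s_j]$ and
  $[[\rho,s_3],s_j]$ are nonzero for all odd $j \ge 3$. Their degrees are $k+3$
  and all integers $\ge k+5$, which proves (a).

  By Labute's theorem on Lie algebras with one relation \cite{labute}, the
  enveloping algebra of $(\mf{s} \otimes \fp)/(\rho)$ has Poincar\'e series
  \[ \Bigl(1-\frac{t^3}{1-t^2}+t^k\Bigr)^{-1}. \]
  Let $t_0$ be the real root of $t^3 = 1-t^2$. The series has nonnegative
  coefficients and no pole in $[0,t_0]$, so its radius of convergence exceeds
  $t_0$. Its $m$th coefficient bounds the rank of $\gr^m\psi \otimes \fp$. On
  the other hand, the rank of $\gr^m\mf{s}$ is asymptotic to $t_0^{-m}/m$ by
  Witt's formula. This proves (b).

  Now assume Vandiver's conjecture, and note that $k+4 \le p+1$. For odd $m$
  with $3 \le m \le p$, we have $X_m \cong \zp$. By Lemma \ref{small},
  $\gr^m\mf{g}^{\ab}$ is cyclic. As $\kappa_m$ is a nonzero map from it to
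  $\zp$, it is generated by $\sigma_m$. For even $m \le p+1$, it has order
  $n_m$ by Theorem \ref{abel}. Induction on $m$ now shows that $\gr^m\psi$ is
  surjective for $m < k$, and that the cokernel of $\gr^k\psi$ is
  $\gr^k\mf{g}^{\ab} \cong X_k$. Since $\gr^j\mf{g} = 0$ for $j = 1,2,4$, no
  nonzero bracket of degree $k+1$, $k+2$ or $k+4$ has a factor of degree $k$,
  $k+2$ or $k+3$. Hence $\gr^{k+1}\psi$ is surjective, and for $m = k+2$ and
  $m = k+4$ the cokernel of $\gr^m\psi$ is $\gr^m\mf{g}^{\ab}$, of order $n_m$.
  This proves (c).
\end{proof}

\section{The stable derivation algebra}

For odd $i \ge 3$, Ihara defines a homomorphism
$\lambda_i \colon \gr^i\mc{D} \ra \z$ such that
\begin{equation} \label{lambda}
  \kappa_i = (p^{i-1}-1)(i-1)!\,\lambda_i \circ \iota
\end{equation}
on $\gr^i\mf{g}$ (\cite{ihara}; see also \cite[\S2]{sh-rel}). The character
$\kappa_i$ of $G$ vanishes on $F^{i+1}G$, and up to a unit it is the
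restriction of the class $\hat\eta_i$ used above.

\begin{proof}[Proof of Theorem \ref{stable}]
  By the hypothesis on ranks, $\iota$ identifies $\gr^j\mf{g} \otimes \qp$ with
  $\gr^j\mc{D} \otimes \qp$ for $j \le m$. In particular,
  $\gr^m\mc{D}^{\ab}$ is finite. By Theorem \ref{abel}, we have
  $\gr^m\mf{g}^{\ab} \cong X_m$, and we may suppose that this is nonzero, so
  that $4 \le m \le p-3$. It suffices to extend each character of
  $\gr^m\mf{g}^{\ab}$ to $\gr^m\mc{D}^{\ab} \otimes \zp$.

  Such a character is the restriction of a cocycle $c$ with values in
  $\qp/\zp(m)$. In the proof of Theorem \ref{field}, we now have $k = m$ and
  $A = \zp(m)$, and $b_i = \hat\eta_{m-i}$. By \eqref{cochain}, the lift
  $\tilde{c}$ of $c$ is a $\qp$-valued function on $G_m$ that satisfies
  \[ \tilde{c}(gg') = \tilde{c}(g)+\tilde{c}(g')
     +\sum_{\substack{3 \le i \le m-3 \\ i \text{ odd}}}
     e_i\kappa_i(g)\kappa_{m-i}(g') \]
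  for certain $e_i \in \zp$. Its restriction to $\gr^m\mf{g}$ is therefore a
  homomorphism $f$ to $\qp$ that lifts the given character. If
  $x \in \gr^i\mf{g}$ and $y \in \gr^{m-i}\mf{g}$, the same formula gives
  \[ f([x,y]) = (e_i-e_{m-i})\kappa_i(x)\kappa_{m-i}(y) \]
  when $i$ is odd and $3 \le i \le m-3$, and $f([x,y]) = 0$ otherwise. Extend
  $f$ linearly to $\gr^m\mc{D} \otimes \qp$. These identities persist by
  bilinearity. By \eqref{lambda}, each $\kappa_i$ takes values in $\zp$ on
  $\gr^i\mc{D}$. Hence $f$ takes values in $\zp$ on $\gr^m[\mc{D},\mc{D}]$, and
  $f \bmod \zp$ is the required extension.
\end{proof}

We end with the limits of these results. One would like
$\gr^m\mf{g}^{\ab} \cong X_m$ for all $m \ge 2$ and all $p$, and we have not
proven this. In odd degree, it would require the torsion of $X_m$, which is
nonzero only if Vandiver's conjecture fails, to appear in $\Omega^*_m$. The cup
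products of Section \ref{relations} all have even twist and do not detect this
torsion. That is the reason for the hypothesis in Theorem \ref{main}c. In even
degree $m > p+1$, Theorem \ref{abel} gives $X_m$ as a quotient of
$\gr^m\mf{g}^{\ab}$, but we have not shown that the kernel vanishes. Finally,
Theorem \ref{stable} makes no assertion about the primes $p < m$ that divide
the numerator of $B_m/m$.

\end{document}
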